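# ON POSTERIOR CONVERGENCE RATES FOR SUMS OF INDEPENDENT RANDOM FUNCTIONS

Claude

*Autonomous unpublished manuscript*

This paper shows that prior concentration governs the posterior rate of convergence, up to a factor $\sqrt{\log n}$, whenever the prior is a sum of independent random elements of a Banach space or is infinitely divisible. The only further requirement is a mild summability condition on individual summands, and neither this condition nor the factor can be removed. The proof rests on a dimension-free inverse theorem for small ball probabilities. Applications include stable processes, infinitely wide neural networks and sums of trees.

**1. Introduction.** General theorems on posterior rates, starting with [12] and [24], have two hypotheses. The first asks that an $\varepsilon_n$-neighborhood of the truth receive prior mass at least $e^{-n\varepsilon_n^2}$, and defines the *concentration rate* $\varepsilon_n$. The second limits the complexity of the whole prior through a sieve and its entropy. Walker, Lijoi and Prünster [32], building on [30], replaced the second hypothesis by a bound on a sum of square roots of prior probabilities. In both of their examples the posterior then converged at the concentration rate. This raises the question of which priors have that property automatically.

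Some restriction is needed, as the counterexample in [4] shows, unless the likelihood is raised to a power less than one [31, 36]. For the ordinary posterior, the main positive answer is that of van der Vaart and van Zanten [29] for Gaussian priors. It uses Borell's inequality and the link between small balls and entropy found in [14]. An extension to $p$-exponential series, with an additional entropy condition, is given in [2]. These arguments depend on log-concavity. For heavy-tailed series and networks, where the usual sieves have too little mass, recent work relies largely on tempered posteriors [1, 7, 21].

The aim of the present paper is to show that independence can take the place of log-concavity. We consider laws of sums of independent random elements of an arbitrary separable Banach space, and their limits. The summands may be basis functions, jumps, kernels, neurons or trees. They need not be symmetric or identically distributed, their directions may be random, and their number is unrestricted. We show that a summability condition of the kind used in [32] need only be checked for *one summand at a time*, and only up to a power of $n$. The posterior then converges at rate $\varepsilon_n\sqrt{\log n}$, which is best possible in this class.

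The reason is a structural fact. Suppose that a sum of independent vectors falls in some ball of radius $\varepsilon$ with probability $e^{-k}$. Then, outside an event of probability $O(e^{-k})$, it lies within $O(\varepsilon)$ of a fixed space of dimension $O(k)$, enlarged by $O(k)$ summands taken from the sum itself or from three fixed realizations of it. All constants are universal. This is a statement of inverse Littlewood–Offord type. The results in [11, 20, 28] concern deterministic vectors with random scalar coefficients in finite dimension, and describe their arithmetic structure. Here the conclusion is linear, and it holds for all norms and all $k$.

In Section 2, we prove this fact, deduce the general theorem on rates and show that it is sharp. In Section 3, the theorem is applied to stable mixtures of kernels, sums of trees and heavy-tailed series.

**2. Posterior convergence rates.** Let $\mathbb B$ be a separable real Banach space. We write $|\cdot|_p$ for the $\ell_p$-norm. The letters $C$ and $c$ denote positive constants that may change from line to line. They are universal until a statistical model is introduced.

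A prior $\Pi$ on $\mathbb B$ is called *additive with intensity* $\nu$ if the following holds for every $\eta>0$. There exist $x_0\in\mathbb B$ and, on one probability space, $W\sim\Pi$ and independent $\xi_1,\dots,\xi_m$ such that

$$
P\Big(\Big\|W-x_0-\sum_j\xi_j\Big\|>\eta\Big)\le\eta,\qquad \sum_jP(\xi_j\in A)\le\nu(A)\tag{1}
$$

for all Borel sets $A\subset\{\|x\|>\eta\}$.

A finite or convergent sum of independent elements is additive, with $\nu$ the sum of their laws. A Gaussian law is additive with $\nu=0$: split its centered version into $m$ i.i.d. parts, with $m$ large, and replace by zero those of norm exceeding $\eta$. A compound Poisson law is additive with $\nu$ its Lévy measure: split it likewise and replace by zero the parts with more than one jump. By the Lévy–Khintchine representation [3], every infinitely divisible law is therefore additive, with its Lévy measure as intensity.

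For $a\in[1/2,1)$ and $\delta>0$, define

$$
K_\delta=\inf\sum_{l}(1+\|g_l\|)^{1-a}\{\nu(A_l)+\nu(A_l)^a\}.\tag{2}
$$

The infimum is over countable Borel partitions $(A_l)$ of $\{\|x\|>\delta\}$ and vectors $g_l$ such that each point of $A_l$ is within $\delta$ of the segment $[-g_l,g_l]$. This is modeled on the sum in [32], with a general exponent as in [34]. The difference is that it involves $\nu$ instead of $\Pi$. We say that $\Pi$ has *polynomial type* if, for some $a$, the quantity $K_\delta$ grows at most like a power of $1/\delta$ as $\delta\to0$.

We begin with the structural result, which makes no assumption on $\nu$.

PROPOSITION 1. *There are universal constants $C_0$ and $C$ with the following property. Let $\xi_1,\dots,\xi_m$ be independent, and suppose that some closed ball of radius $\varepsilon>0$ contains $\sum_j\xi_j$ with probability at least $e^{-k}$, where $k\ge1$. Take independent copies $\xi',\xi'',\xi'''$ of the sequence and set*

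$$v_j=\xi_j-\xi_j',\qquad v_j'=\xi_j''-\xi_j'''.$$

*Let $N=\lceil C_0k\rceil$, let $\pi_1,\dots,\pi_m$ be further independent variables, uniform on $\{1,\dots,N\}$, and put $Y_b=\sum_{j:\pi_j=b}v'_j$. Then, with probability at least $1-3e^{-k}$, there are real numbers $\beta_b,c_j,c_j'$ such that*

$$
\Big\|\sum_jv_j-\sum_{b=1}^N\beta_bY_b-\sum_j(c_jv_j+c'_jv'_j)\Big\|\le C\varepsilon,\tag{3}
$$

*where $\max_b|\beta_b|\le C$, $\sum_j(|c_j|+|c_j'|)\le Ck$, and at most $Ck$ of the $c_j,c_j'$ are nonzero.*

The proof uses four known inequalities.

(a) If $P$ is a product measure and $P(G)>0$, then, outside a set of probability $2^{-t}P(G)^{-2}$, each $x$ admits $y,y'\in G$ with $\#\{j:x_j\notin\{y_j,y_j'\}\}<t$ ([26], Theorem 3.1.1).

(b) If $s$ is uniform on $\{-1,1\}^p$ and $D(s)$ is its Euclidean distance to the convex hull of a subset $A$, then $Ee^{D(s)^2/16}\le1/P(A)$ ([26], Theorem 4.1.1).

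(c) If $M$ points $t\in[-1,1]^p$ have mutual Euclidean distances at least $u$, then $E\max_t\langle s,t\rangle\ge c\min(u\sqrt{\log M},u^2)$ ([27], Theorem 6.4.1).

(d) If a function $F$ of independent variables changes by at most $d_j$ when the $j$th variable is changed, then $P(F\le EF-x)\le\exp(-2x^2/\sum_jd_j^2)$ for $x\ge0$ [17].

Call a finite family $(u_i)_{i\in I}$ in $\mathbb B$ *$(r,\kappa)$-tight* if there is $A\subset\{-1,1\}^I$, of uniform probability at least $e^{-\kappa}$, such that

$$\Big\|\sum_i(s_i-s_i')u_i\Big\|\le r\qquad\text{for all }s,s'\in A.$$

Tightness is unaffected by changing the signs of the $u_i$. It passes to subfamilies, by taking the largest section of $A$. When two families are joined, both parameters add. Finally, any $t$ vectors are $(0,t\log2)$-tight.

LEMMA 1. *In the setting of Proposition 1, the family $(v_j)$ is $(8\varepsilon,13k)$-tight with probability at least $1-e^{-k}$.*

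PROOF. We have $P(\|\sum v_j\|\le2\varepsilon)\ge e^{-2k}$. Let $q(v)$ be the proportion of sign vectors $s$ with $\|\sum s_jv_j\|\le2\varepsilon$. The $v_j$ are independent and symmetric, so $Eq(v)\ge e^{-2k}$. Hence $G=\{q\ge e^{-2k}/2\}$ has probability at least $e^{-2k}/2\ge e^{-3k}$, and its members are $(4\varepsilon,3k)$-tight.

Apply (a) with $t=7k/\log2$. With probability at least $1-e^{-k}$, the family $v$ splits into two subfamilies of members of $G$ and fewer than $t$ other vectors. The parameters add up to at most $(8\varepsilon,13k)$. $\square$

In the next two lemmas, $(u_i)_{i\in I}$ is a fixed $(\kappa,\kappa)$-tight family with $\kappa\ge1$. Set

$$T=\{(\varphi(u_i))_{i\in I}:\varphi\in\mathbb B^*,\ \|\varphi\|\le1\},$$

which is convex and symmetric. If $y,y'$ belong to the convex hull of $A$ and $t\in T$, then $|\langle y-y',t\rangle|\le\kappa$. Taking $y$ and $y'$ nearest to $s$ and $-s$ gives

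$$|\langle s,t\rangle|\le\kappa/2+|t|_2\{D(s)+D(-s)\}/2.$$

By (b), therefore,

$$
E\sup_{t\in T,\,|t|_2\le r}\langle s,t\rangle\le\kappa/2+4r\sqrt\kappa,\tag{4}
$$

and, with probability at least $1-2e^{-x}$,

$$
|\langle s,t\rangle|\le\kappa/2+4\sqrt{\kappa+x}\,|t|_2\qquad\text{for all }t\in T.\tag{5}
$$

The same bounds hold for every subfamily.

The next lemma uses a localization argument familiar from learning theory (see, for example, [18]). The random signed block sums are those of the sketch in [8].

LEMMA 2. *Let $I=\{1,\dots,m\}\times\{0,1\}$ and $N=\lceil C_1\kappa\rceil$, where $C_1$ is a large universal constant. Let $e_j\in\{0,1\}$, $s_j,s_j'\in\{-1,1\}$ and $\pi_j\in\{1,\dots,N\}$ be independent and uniform. Put*

$$V=\sum_js_ju_{j,1-e_j},\qquad Y_b=\sum_{j:\pi_j=b}s_j'u_{j,e_j}.$$

*With probability at least $1-5e^{-\kappa}$, there are $\beta$ and $c$ with $|\beta|_\infty\le C$, $|c|_1\le C\kappa$ and $\|V-\sum\beta_bY_b-\sum c_iu_i\|\le C\kappa$.*

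PROOF. Consider the random seminorm

$$F(t)=\sum_{b=1}^N\Big|\sum_{j:\pi_j=b}s'_jt_{j,e_j}\Big|.$$

Set $r=\sqrt{2N}$ and $T_r=\{t\in T:|t|_\infty\le1,\ |t|_2=r\}$. We first show that $F>\kappa$ throughout $T_r$ with high probability.

Fix $t\in T_r$. Each inner sum $Z$ in $F(t)$ is a sum of independent symmetric variables bounded by one, with $EZ^2=r^2/(2N)=1$. Thus $EZ^4\le4$, and Hölder's inequality gives $E|Z|\ge1/2$. So $EF(t)\ge N/2$. Changing $(e_j,s'_j,\pi_j)$ changes $F(t)$ by at most $2\max(|t_{j,0}|,|t_{j,1}|)$. By (d),

$$P(F(t)\le N/4)\le e^{-N/64}.$$

Let $\mathcal N$ be a maximal $r/80$-separated subset of $T_r$. By (c) and (4),

$$c\min\big(r\sqrt{\log|\mathcal N|},\,r^2\big)\le5r\sqrt\kappa.$$

For large $C_1$ we have $cr^2>5r\sqrt\kappa$. Hence $\log|\mathcal N|\le C\kappa$, with $C$ not depending on $C_1$. Enlarging $C_1$, we find that $F>N/4$ on $\mathcal N$ with probability at least $1-e^{-\kappa}$.

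Next, $F(t)$ is the maximum of $\sum_j\sigma_{\pi_j}s_j't_{j,e_j}$ over $\sigma\in\{-1,1\}^N$. Condition on $e$ and $\pi$. For each $\sigma$, apply (5) to the subfamily $(u_{j,e_j})$ with $x=N+\kappa$. A union bound shows that, with probability at least $1-2e^{-\kappa}$,

$$F(t)\le\kappa/2+4r|t|_2\qquad\text{for all }t\in T.$$

If $t\in T_r$ and $t'\in\mathcal N$ are within $r/80$, this bound at $(t-t')/2$ gives $F(t-t')\le\kappa+N/10$. Hence $F(t)>3N/20-\kappa\ge\kappa$, as claimed.

Now let $\varphi\in\mathbb B^*$ satisfy

$$\|\varphi\|\le1,\qquad\max_i|\varphi(u_i)|\le1,\qquad\sum_b|\varphi(Y_b)|\le\kappa.$$

The corresponding $t\in T$ has $F(t)\le\kappa$. It follows that $|t|_2<r$, since otherwise $rt/|t|_2$ would be a point of $T_r$ with $F\le\kappa$. Apply (5), given $e$, to the subfamily $(u_{j,1-e_j})$ with $x=\kappa$. Outside a further event of probability $2e^{-\kappa}$, all such $\varphi$ satisfy $\varphi(V)\le C\kappa$. By homogeneity,

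$$\varphi(V)\le C\Big\{\kappa\|\varphi\|+\kappa\max_i|\varphi(u_i)|+\sum_b|\varphi(Y_b)|\Big\}\qquad\text{for all }\varphi\in\mathbb B^*.$$

The expression in braces is the support function of the closed convex set

$$\{\|x\|\le\kappa\}+\kappa\operatorname{conv}\{\pm u_i\}+\sum_b[-Y_b,Y_b].$$

The Hahn–Banach theorem completes the proof. $\square$

It remains to make $c$ sparse without losing more than a constant factor. We do so by minimizing an $\ell_1$-penalty with perturbed weights.

LEMMA 3. *For every $c\in\mathbb R^I$ there is $\tilde c$, with at most $400\kappa$ nonzero entries, such that*

$$\Big\|\sum_i(c_i-\tilde c_i)u_i\Big\|+|\tilde c|_1\le C|c|_1.$$

PROOF. Put $z=\sum c_iu_i$ and $\Psi(x)=\|z-\sum x_iu_i\|+|x|_1$, so that $\Psi(c)=|c|_1$. Fix a universal $\gamma\in(0,1/2)$ such that a set of $p$ elements has at most $e^{p/400}$ subsets of size greater than $(1-\gamma)p$.

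We claim the following. If $x$ has support $J$ of size $p\ge400\kappa$, and $\eta=2\kappa/p$, then some $x'$ with at most $(1-\gamma)p$ nonzero entries satisfies

$$
\Psi(x')\le\frac{1+\eta}{1-\eta}\Psi(x)\le e^{3\eta}\Psi(x).\tag{6}
$$

The lemma follows by iteration, because the successive values of $\eta$ sum to at most $1/(200\gamma)$.

To prove the claim, change signs so that $x\ge0$. For $\sigma\in\{-1,1\}^J$, let $x^\sigma$ minimize

$$\Big\|z-\sum_{j\in J}y_ju_j\Big\|+\sum_{j\in J}(1+\eta\sigma_j)y_j\qquad\text{over }y\in[0,\infty)^J.$$

Each $x^\sigma$ satisfies (6). If $h$ vanishes off the support of $x^\sigma$, then small multiples of $\pm h$ are admissible perturbations. Minimality and the triangle inequality give

$$
\Big|\sum_j(1+\eta\sigma_j)h_j\Big|\le\Big\|\sum_jh_ju_j\Big\|.\tag{7}
$$

Suppose that every $x^\sigma$ has more than $(1-\gamma)p$ nonzero entries. Then a proportion at least $e^{-p/400}$ of the $\sigma$ share one support $J'$, of size $q\ge p/2$. Let $\Sigma\subset\{-1,1\}^{J'}$ consist of their restrictions, and let $A\subset\{-1,1\}^{J'}$ witness the tightness of $(u_j)_{j\in J'}$. Both sets have probability at least $e^{-q/200}$. By (d), the expected Hamming distance from a uniform point to either set is at most $q/20$.

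Hence there are a sign vector $y$ and points $\sigma,\sigma'\in\Sigma$ and $s,s'\in A$ such that $\sigma_j=s_j=y_j$ and $\sigma'_j=s'_j=-y_j$ for all but at most $q/5$ indices. Consequently,

$$\langle\sigma-\sigma',s-s'\rangle\ge16q/5-4q/5>p.$$

On the other hand, (7) for $\sigma$ and for $\sigma'$, with $h=s-s'$, gives $\eta\langle\sigma-\sigma',s-s'\rangle\le2\kappa=\eta p$. This contradiction proves the claim. $\square$

PROOF OF PROPOSITION 1. Set $\kappa=26k$ and $C_0=26C_1$, and rescale the norm so that $16\varepsilon=\kappa$. Let $(u_{j,0})$ and $(u_{j,1})$ be independent copies of $(v_j)$. By Lemma 1, their union is $(\kappa,\kappa)$-tight with probability at least $1-2e^{-k}$. The pairs $(s_ju_{j,1-e_j},s_j'u_{j,e_j})$ have the same joint law as the pairs $(v_j,v_j')$. Condition on $u$, apply Lemma 2, and then apply Lemma 3 to the resulting $c$. The total probability of failure is at most $2e^{-k}+5e^{-26k}\le3e^{-k}$. $\square$

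We now turn Proposition 1 into a decomposition of the prior. Throughout, $\rho$ is any number with $\Pi(\|w\|>\rho)\le1/100$.

PROPOSITION 2. *Let $\Pi$ be additive and give mass at least $e^{-k}$, $k\ge1$, to some closed ball of radius $\varepsilon$. Let $(A_l,g_l)$ be admissible in* (2)*, with sum $K<\infty$. Then there are vectors $z,y_1,\dots,y_N$ and numbers $q_l\ge0$ with*

$$N\le Ck,\qquad\|y_b\|\le2\rho+2\varepsilon,\qquad\sum_l(1+\|g_l\|)^{1-a}q_l^a\le CK,$$

*and a decomposition $\Pi=\mu_*+\sum_J\mu_J$ into positive measures, indexed by sets $J$ of at most $Ck$ labels, such that:*

(i) *$\mu_*(\mathbb B)\le Ce^{-k}$ and $\mu_J(\mathbb B)\le\prod_{l\in J}q_l$;*

(ii) *$\mu_J$ is concentrated within distance $C(\varepsilon+k\delta)$ of*

$$Z_J=z+\sum_{b=1}^N[-C,C]\,y_b+\sum_{l\in J}[-Ck,Ck]\,g_l.$$

PROOF. Take $\eta=\min(\varepsilon,\delta,e^{-k}/100)$ in (1). Then Proposition 1 applies with $2\varepsilon$ and $2k$. Write $\omega=(\xi',\xi'',\xi''',\pi)$, which we take independent of $(W,\xi)$. Let $p(\omega)$ be the conditional probability that the conclusion of Proposition 1 fails. Let $\Lambda(\omega)$ be the set of $l$ such that $A_l$ contains a term of $\xi'$, $\xi''$ or $\xi'''$. We have

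$$Ep(\omega)\le3e^{-2k},\qquad E\sum_{l\in\Lambda}(1+\|g_l\|)^{1-a}\le3K.$$

Given $\pi$, the $Y_b$ are independent and symmetric. Lévy's inequality ([15], Proposition 2.3) yields

$$P\big(\max_b\|Y_b\|>2\rho+2\varepsilon\big)\le2P\Big(\Big\|\sum_jv_j'\Big\|>2\rho+2\varepsilon\Big)\le8/100.$$

By Markov's inequality, we can thus fix $\omega$ such that $p(\omega)\le12e^{-2k}$, the sum over $\Lambda$ is at most $12K$, and all $\|Y_b\|\le2\rho+2\varepsilon$. Set $z=x_0+\sum\xi_j'$ and $y_b=Y_b$. Set $q_l=1$ for $l\in\Lambda$ and $q_l=\nu(A_l)$ otherwise.

In the last sum of (3), each $v_j$ or $v_j'$ is a difference of two summands. Replace a summand by zero if its norm is at most $\delta$, and by a nearest point of $[-g_l,g_l]$ if it belongs to $A_l$. The total error is at most $Ck\delta$. So, outside probability $p(\omega)+\eta$, one of the events

$$\Omega_J=\{\operatorname{dist}(W,Z_J)\le C(\varepsilon+k\delta)\}\cap\bigcap_{l\in J\setminus\Lambda}\{\xi_j\in A_l\text{ for some }j\}$$

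occurs. Different cells must be occupied by different summands. Independence and (1) therefore give $P(\Omega_J)\le\prod_{l\in J}q_l$. Make the countably many $\Omega_J$ disjoint, let $\mu_J(B)=P(W\in B,\ \Omega_J)$, and let $\mu_*$ be the remainder. $\square$

Consider now data with density $p_w^{(n)}$, $w\in\mathbb B$, generated from a true value $w_0$. With $R_n(w)=p^{(n)}_w/p^{(n)}_{w_0}$, the posterior is

$$\Pi_n(B)=\frac1{I_n}\int_BR_n(w)\,\Pi(dw),\qquad I_n=\int R_n(w)\,\Pi(dw).$$

We assume that there are a pseudometric $d$ and a constant $L\ge1$ satisfying the following standard conditions, none of which involves the prior.

(M1) $d(w,w')\le L\|w-w'\|$.

(M2) For each $w_1$, with $r=d(w_1,w_0)$, there is a test $\psi$ such that $E_{w_0}\psi\le e^{-nr^2/L}$ and $E_w(1-\psi)\le e^{-nr^2/L}$ whenever $d(w,w_1)\le r/L$.

(M3) If $\|w-w_0\|\le1$, the mean and the variance of $-\log R_n(w)$ under $w_0$ are at most $Ln\|w-w_0\|^2$.

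They hold for i.i.d. sampling from $f_w=e^w/\int e^w\,d\lambda$, where $\lambda$ is a finite measure, the norm is the supremum norm and $d$ is the Hellinger distance $h$. They hold for logistic binary regression, with the $L_2$-norm and the Hellinger distance. They also hold in Gaussian white noise and in fixed-design Gaussian regression with known variance, where $d$ is the distance given by the (empirical) $L_2$-norm. See [13] for the tests and [29], Section 3, for the other conditions.

The space, the prior, the exponent $a$ and $w_0$ may all depend on $n$, but $L$ may not.

THEOREM 1. *Let $\Pi$ be additive and assume* (M1)–(M3)*. Suppose that $\varepsilon_n\le1$, $n\varepsilon_n^2\to\infty$ and*

$$
\Pi(\|w-w_0\|\le\varepsilon_n)\ge e^{-n\varepsilon_n^2}.\tag{8}
$$

*Put $\delta_n=1/(n\varepsilon_n)$ and $\ell_n=(1-a)^{-1}\log(n+\rho+K_{\delta_n})$. Then, for a constant $M$ depending only on $L$,*

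$$\Pi_n\big(d(w,w_0)>M\varepsilon_n\sqrt{\ell_n}\big)\to0\qquad\text{in probability}.$$

*If $d(w,w')=\|w-w'\|$, the conclusion also holds with*

$$
\ell_n=\frac1{1-a}\log\Big(e+\frac{K_{\delta_n}}{n\varepsilon_n^2}\Big).\tag{9}
$$

PROOF. Write $\varepsilon=\varepsilon_n$, $k=n\varepsilon^2$ and $r_n=M\varepsilon\sqrt{\ell_n}$. Constants may now depend on $L$. We may assume that $K_{\delta_n}<\infty$.

Let $\bar\Pi$ be $\Pi$ conditioned on the ball in (8). By Jensen's inequality, $\log I_n\ge-k+\int\log R_n\,d\bar\Pi$. By (M3) and Chebyshev's inequality,

$$
I_n\ge e^{-3Lk}\qquad\text{with probability at least }1-1/(Lk).\tag{10}
$$

Apply Proposition 2 with $5Lk$ in place of $k$, with $\delta=\delta_n=\varepsilon/k$, and with $K\le K_{\delta_n}+1$. By Markov's inequality, $\int R_n\,d\mu_*\le e^{-4Lk}$ with probability tending to one. Moreover,

$$
\sum_J\mu_J(\mathbb B)^a\prod_{l\in J}(1+\|g_l\|)^{1-a}\le\sum_{s\le Ck}\frac{(CK)^s}{s!}\le(e+K/k)^{Ck}.\tag{11}
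$$

Choose an $\varepsilon$-net of each $Z_J$, and split $\mu_J$ into pieces $\mu$, each concentrated within norm distance $C\varepsilon$ of one net point $w_1$. Retain only the pieces that charge $\{d(w,w_0)>r_n\}$. If $M$ is large, a retained piece has $r=d(w_1,w_0)\ge r_n/2$ and is concentrated on $\{d(w,w_1)\le r/L\}$. With $\psi$ from (M2) and $U=\int R_n\,d\mu$, Hölder's inequality gives

$$
EU^a\le(EU)^a(E\psi)^{1-a}+\{EU(1-\psi)\}^a\le2\mu(\mathbb B)^ae^{-(1-a)nr^2/L}.\tag{12}
$$

For any $t$ pieces of $\mu_J$, concavity gives $\sum\mu(\mathbb B)^a\le t^{1-a}\mu_J(\mathbb B)^a$. Let $U_n$ be the sum of the $U$ over all retained pieces, so that $U_n^a\le\sum U^a$.

In the general case, form the net by discretizing each coefficient in $Z_J$. Since $k\le n$ and $1/\varepsilon\le\sqrt n$, it needs at most $(n+\rho)^{Ck}\prod_{l\in J}(1+\|g_l\|)$ points. By (11) and (12),

$$EU_n^a\le2\exp\{Ck\log(n+\rho+K)-(1-a)nr_n^2/(4L)\}.$$

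If $d$ is the norm distance, take a maximal $\varepsilon$-separated net instead. As $Z_J$ has dimension at most $Ck$, a volume comparison shows that at most $(1+2^{i+2}r_n/\varepsilon)^{Ck}$ net points have $2^{i-1}r_n\le r<2^ir_n$. For large $M$, this number is at most $\exp\{4^inr_n^2/(8L)\}$ for all $i\ge0$. Summing (12) within each shell, then over $i$ and then over $J$, gives

$$EU_n^a\le4\exp\{Ck\log(e+K/k)-(1-a)nr_n^2/(8L)\}.$$

In either case $EU_n^a\le e^{-5Lk}$ for large $M$, so $U_n\le e^{-4Lk}$ with probability tending to one. Together with (10), this bounds the posterior probability in question by $2e^{-Lk}$, with probability tending to one. $\square$

COROLLARY 1. *For a fixed additive prior of polynomial type,* (8) *implies convergence at rate $\varepsilon_n\sqrt{\log n}$. If, in addition, $d$ is the norm distance and*

$$-\log\Pi(\|w-w_0\|\le\varepsilon)=\varepsilon^{-\gamma+o(1)}\qquad\text{as }\varepsilon\to0,$$

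*for a fixed $w_0$ and some $\gamma>0$, then, for every $\tau>0$,*

$$\Pi_n\big(n^{-1/(2+\gamma)-\tau}<\|w-w_0\|<n^{-1/(2+\gamma)+\tau}\big)\to1\qquad\text{in probability}.$$

PROOF. Since $1/n\le\delta_n\to0$, we have $\ell_n=O(\log n)$. For the second assertion, take $\varepsilon_n=n^{-1/(2+\gamma)+\tau'}$, where $\tau'>0$ is small, $\tau'<\tau$ and $2\tau'<\gamma\tau$. This gives the upper bound. The inner ball has prior mass $o(e^{-3Ln\varepsilon_n^2})$. Hence (10) and Markov's inequality give the lower bound, as in [6]. $\square$

For Gaussian priors $K_\delta=0$, and (9) recovers the rate of [29] in regression without loss. In density estimation, [29] is sharper by $\sqrt{\log n}$ for those priors. For additive priors in general, however, the losses in Theorem 1 are real.

THEOREM 2. (i) *In density estimation on $[0,1)$ with $f_0=1$, there are a fixed additive prior of polynomial type and a subsequence of sample sizes along which* (8) *holds with $\varepsilon_n=2n^{-3/8}$, while*

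$$\Pi_n\big(h(f_w,f_0)\le c\,\varepsilon_n\sqrt{\log n}\big)\to0\qquad\text{in probability}.$$

(ii) *Let $\varepsilon_n\le1$ satisfy $n\varepsilon_n^2\to\infty$, and let $\lambda_n\ge1$ be arbitrary. In Gaussian white noise there are additive priors satisfying* (8) *for which* (9)*, with $a=1/2$, is at most $C\lambda_n$, while*

$$\Pi_n\big(\|w-w_0\|\le c\,\varepsilon_n\sqrt{\lambda_n}\big)\to0\qquad\text{in probability}.$$

PROOF. Both parts use one observation. Suppose that an indicator has prior probability $p$ and likelihood ratio $\Lambda$, where $E\Lambda=1$ and $E\Lambda^2\le1/p$. By Jensen's inequality under the measure $\Lambda\,dP$, its expected posterior probability is

$$
E\frac{p\Lambda}{1-p+p\Lambda}\ge\frac p{1+pE\Lambda^2}\ge\frac p2.\tag{13}
$$

(i) For $i\ge2$, put $m_i=2^{2^i}$ and $\tau_i^2=(\log m_i)/(4m_i)$. Let $\chi_{ij}$ equal $1$ and $-1$ on the two halves of the $j$th dyadic interval of length $1/m_i$, and zero elsewhere. Define

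$$W=\sum_{i\ge2}\sum_{j\le m_i}B_{ij}\log(1+\tau_i\chi_{ij}),$$

where the $B_{ij}$ are independent Bernoulli variables with means $m_i^{-1/2}$. The series converges uniformly, in the closed span of the dyadic step functions. The function $e^W$ integrates to one and lies between two positive constants. Only $O(\delta^{-3})$ summands can have norm exceeding $\delta$, so the prior has polynomial type.

Let $m=m_i$ and $n=m^2$. With probability at least $e^{-4\sqrt m}=e^{-n\varepsilon_n^2}$, all indicators up to level $i$ vanish. In that case $\|W\|_\infty\le C\sqrt{\log m}/m\le\varepsilon_n$ for large $i$. This proves (8) with $w_0=0$.

The likelihood factorizes, so the $B_{ij}$ remain independent under the posterior. Condition on the numbers $n_j$ of observations in the intervals of level $i$. The likelihood ratios $\Lambda_j$ of the $B_{ij}$ are then independent, with mean one and second moment $(1+\tau_i^2)^{n_j}$. At least half of the intervals have $n_j\le2m$, and for them $E\Lambda_j^2\le\sqrt m$. By (13), under the joint law of the data and a posterior draw, $\sum_jB_{ij}$ dominates a binomial variable with mean $\sqrt m/4$. It thus exceeds $\sqrt m/8$ with probability tending to one.

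If $B_{ij}=1$, then $\int\chi_{ij}(f_W-1)\ge c\tau_i/m$. By the Cauchy–Schwarz inequality, the corresponding interval contributes at least $c\tau_i^2/m$ to $\int(f_W-1)^2$. Since $f_W$ is bounded,

$$h^2(f_W,f_0)\ge c\sqrt m\,\tau_i^2/m\ge c\,\varepsilon_n^2\log n.$$

(ii) Put $k=n\varepsilon_n^2$, $p=e^{-\lambda_n}$, $m=\lfloor k/(2p)\rfloor$ and $\tau^2=\lambda_n/n$. Let $w_0=0$ and $W=\tau\sum_{j\le m}B_je_j$, where the $e_j$ are orthonormal and the $B_j$ are independent Bernoulli variables with mean $p$. Then $P(W=0)\ge e^{-k}$ and $K_\delta\le2m\sqrt{p(1+\tau)}$. This gives (8) and the bound on (9). The likelihood ratios are independent, with $E\Lambda_j^2=e^{n\tau^2}=1/p$. By (13), a posterior draw has $\sum B_j\ge k/8$, and hence $\|W\|^2\ge\varepsilon_n^2\lambda_n/8$, with probability tending to one. $\square$

Since $\lambda_n$ is arbitrary, some condition on the summands is necessary. Nor does Theorem 1 extend to arbitrary mixtures of additive priors. In white noise with $w_0=0$ and $\varepsilon_n\to0$, mix equally a point mass at distance $\varepsilon_n$ from zero and the law $N(0,m^{-1}I_m)$, where $m/n^2\to\infty$. Both components have $\nu=0$. Their integrated likelihood ratios tend to zero and one, respectively, so the posterior settles at distance about one from the truth.

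For the examples we need a way to bound $K_\delta$, similar to one used in [32]. Let $F_0=\varnothing$. For $i\ge1$, let $F_i$ be a Borel set covered by $N_i$ balls of radius $\delta$ whose centers have norm at most $b_i$. Suppose that $\nu(\{\|x\|>\delta\}\setminus F_{i-1})\le t_i\to0$. Making the balls disjoint and using concavity, we obtain

$$
K_\delta\le\sum_{i\ge1}(1+b_i)^{1-a}\big(t_i+N_i^{1-a}t_i^a\big).\tag{14}
$$

**3. Illustrations.** In each example below, a crude estimate for a single summand reduces the problem to the computation of prior mass.

3.1. *Stable mixtures of kernels.* Let $g_\theta\in\mathbb B$ be a measurable family of kernels with $\|g_\theta\|\le1$. Let $G$ be a probability measure such that, for some $D$,

$$
G\{\theta':\|g_{\theta'}-g_\theta\|\le r\}\ge(r/2)^D\qquad\text{for all }\theta\text{ and }0<r\le1.\tag{15}
$$

For $0<\alpha<2$, consider $W=\sum_jz_jg_{\theta_j}$, where $(z_j,\theta_j)$ is a Poisson process with intensity $|z|^{-1-\alpha}dz\,G(d\theta)$, summed in decreasing order of $|z_j|$. We assume that the sum converges in $\mathbb B$, as it does if $\alpha<1$ or if $\mathbb B$ is a Hilbert space. These priors belong to the class studied in [33]. They include the infinitely wide networks with heavy-tailed weights proposed by Neal [19].

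By (15), the kernels can be covered by $O(r^{-D})$ balls of radius $r$. In (14), let $F_i$ be the closure of $\{zg_\theta:|z|\le2^i\delta\}$. For $\delta\le1$ we may take

$$b_i=2^i,\qquad N_i\le C2^{i(D+1)},\qquad t_i=C(2^i\delta)^{-\alpha}.$$

If $(1-a)(D+2)<a\alpha$, then $K_\delta\le C\delta^{-\alpha}$. So all these priors have polynomial type.

Write $Q(\varepsilon)=\sup_xP(\|W-x\|\le\varepsilon)$. The next result parallels the Gaussian theorem of [29], with approximation by a few kernels in place of approximation from the reproducing kernel Hilbert space.

COROLLARY 2. *Assume* (M1)–(M3)*. Let $\varepsilon_n\to0$, $n\varepsilon_n^2\to\infty$ and $Q(\varepsilon_n)\ge e^{-n\varepsilon_n^2}$. Suppose that $w_0$ is within $\varepsilon_n$ of a sum $\sum_{i\le m}\zeta_ig_{\vartheta_i}$ with $|\zeta_i|\le n$ and $m\log n\le n\varepsilon_n^2$. Then the posterior converges at rate $\varepsilon_n\sqrt{\log n}$.*

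PROOF. Put $r=1/(2n^3)$ and $E_i=\{(z,\theta):|z-\zeta_i|\le r,\ \|g_\theta-g_{\vartheta_i}\|\le r\}$. By (15), each $E_i$ has intensity at least $n^{-C}$. By thinning, split off $2m$ independent Poisson processes, each of total intensity $n^{-C}/(2m)$: one carried by each $E_i$, and one with the reflected intensity under $z\mapsto-z$. With probability at least $n^{-C'm}$, each of the former has exactly one point and the latter have none. Their joint contribution to $W$ is then within $1/n$ of $\sum\zeta_ig_{\vartheta_i}$.

The remainder $W'$ is symmetric and infinitely divisible. It is therefore distributed as $U-U'$, where $U$ and $U'$ are i.i.d. and the law of $U$ is a convolution factor of $\Pi$. Hence $\sup_xP(\|U-x\|\le\varepsilon_n)\ge Q(\varepsilon_n)$, and $P(\|W'\|\le2\varepsilon_n)\ge Q(\varepsilon_n)^2$. It follows that $\Pi(\|w-w_0\|\le4\varepsilon_n)\ge e^{-Cn\varepsilon_n^2}$. Apply Corollary 1 to a multiple of $\varepsilon_n$. $\square$

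Consider first density estimation on $[0,1]$, with $g_\theta(x)=(x-\theta)_+$, $G$ uniform and $1\le\alpha<2$. Then $W$ is an integrated stable Lévy process. With $\beta=1+1/\alpha$, it is shown in [16] that $-\log P(\|W\|_\infty\le\varepsilon)\le C\varepsilon^{-1/\beta}$.

Suppose that $w_0=\log f_0-\log f_0(0)$ is the integral of a right-continuous function $w_0'$ of finite $\alpha$-variation. This means that $\sum|w_0'(x_{i+1})-w_0'(x_i)|^\alpha$ is bounded over all partitions. Cut $[0,1]$ each time that $w_0'$ has moved by $m^{-1/\alpha}$, and also at the multiples of $1/m$. This produces $O(m)$ intervals. The linear interpolant of $w_0$ has error $O(m^{-\beta})$, and is a combination of $O(m)$ kernels with bounded coefficients. Corollary 2 gives the Hellinger rate

$$(\log n/n)^{\beta/(2\beta+1)}\sqrt{\log n}.$$

The class contains all $\beta$-Hölder log densities, so this is minimax up to the logarithms.

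Consider next Gaussian white noise, with arbitrary kernels satisfying (15). Let $\mathcal G$ be the closed convex hull of $\{\pm g_\theta\}$.

COROLLARY 3. *Let $\alpha\le1$. Suppose that the logarithm of the $\varepsilon$-covering number of $\mathcal G$ is $O(\varepsilon^{-\gamma})$, where $0<\gamma\le2$. Then, for every $w_0$ in a multiple of $\mathcal G$, the posterior converges at rate $n^{-1/(2+\gamma)}\log n$.*

PROOF. For large $C$, there are no points with $|z_j|>C$, except with small probability. The points with $|z_j|\le1/n$ contribute a vector with second moment $O(1/n)$. For the others, $E\sum|z_j|=O(\log n)$. So, with probability at least $1/2$, $W$ is within $C/\sqrt n$ of $(C\log n)\mathcal G$. Hence $-\log Q(\varepsilon)\le C(\log n/\varepsilon)^\gamma$ when $\varepsilon\le1$ and $\sqrt n\,\varepsilon$ is large.

For the approximation we use partial coloring, an idea due to Beck [5]. Let $v=\sum_{j\le p}c_ju_j$, where $u_j\in\{\pm g_\theta\}$, $c_j>0$ and $\sum c_j\le1$. Cover $\mathcal G$ by at most $e^{p/20}$ balls of radius $Cp^{-1/\gamma}$. Classify sign vectors $s$ by the value of $\sum s_j$ and by a ball containing $\sum s_jc_ju_j$. For large $p$, some class has more than $2^pe^{-p/8}$ members. It thus contains $s$ and $s'$ differing in more than $p/4$ places.

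The vector $\chi=(s-s')/2$ has at least $p/8$ entries of each sign. Replace $c_j$ by $c_j(1\pm\chi_j)$, with the common sign chosen so that the total weight does not increase. This removes at least $p/8$ terms and moves $v$ by at most $Cp^{-1/\gamma}$. By iteration, each element of $\mathcal G$ is within $Cm^{-1/\gamma}$ of a combination of $m$ kernels with coefficients bounded by one. Corollary 2 now applies with $\varepsilon_n=Cn^{-1/(2+\gamma)}\sqrt{\log n}$. $\square$

When the entropy has exact order $\varepsilon^{-\gamma}$, the minimax rate over $\mathcal G$ is $n^{-1/(2+\gamma)}$ [35]. A Cauchy mixture is therefore minimax over the convex hull of its own kernels, up to a logarithm and without any tuning.

For $g_\theta=1_{[\theta,1]}$, the prior is the Cauchy process and $\gamma=1$. The rate is $n^{-1/3}\log n$ at every function of bounded variation.

For $g_\theta(x)=(\omega\cdot x+b)_+/3$ on the unit ball of $\mathbb R^q$, $q\ge2$, with $(\omega,b)$ uniform on $S^{q-1}\times[-2,2]$, the prior is an infinitely wide ReLU network. Here $\gamma=2q/(q+3)$ by [25], and the rate is

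$$n^{-(q+3)/(4q+6)}\log n.$$

This is faster than $n^{-1/4}$ in every dimension. In the corresponding regression problem, linear estimators cannot improve on $n^{-3/(2q+6)}$ [22].

3.2. *Sums of trees.* In the model of [9], a regression function of $p$ covariates is a sum of $m$ i.i.d. trees with centered normal leaf values. Rates for such models have been derived by building sieves for the whole forest; see, for example, [23]. Theorem 1 requires an estimate for one tree only.

Take fixed-design Gaussian regression. Let $p$ be at most a power of $n$, and let the leaf variances be bounded. Suppose that a tree has at least $i$ leaves with probability at most $Ce^{-ci}$. This holds for the original prior in [9], whose branching is subcritical beyond a fixed depth.

Let $F_i$ consist of the trees with at most $i$ leaves and values in $[-i,i]$. They induce at most $(Cnp)^i$ partitions of the design points, each with at most $\min(i,n)$ nonempty cells. For $\delta\ge1/n$, we may therefore take $N_i\le n^{Ci}$, $b_i=i$ and $t_i=Cme^{-ci}$ in (14). With $1-a=c'/\log n$ and $c'$ small, this gives $K_\delta\le Cm$. Thus, for any true function and any number of trees, (8) alone yields the rate

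$$\varepsilon_n\Big\{\log n\,\log\Big(e+\frac m{n\varepsilon_n^2}\Big)\Big\}^{1/2}.$$

This is $O(\varepsilon_n\log n)$ even if the number of trees is an arbitrary power of the sample size.

3.3. *Heavy-tailed series.* Let $W=\sum_j\sigma_j\zeta_je_j$ be a convergent series, where the $e_j$ are linearly independent unit vectors and the $\zeta_j$ are independent. Suppose that $P(|\zeta_j|>t)\le Ct^{-b}$ and that $\sum_j\sigma_j^{b'}<\infty$ for some $0<b'<b$. In (2), use the cells $\{te_j:2^{i-1}\delta<|t|\le2^i\delta\}$ with the vectors $2^i\delta e_j$. For $a$ close to one and $\delta\le1$,

$$K_\delta\le C\sum_{i,j}2^{i(1-a)}\Big(\frac{\sigma_j}{2^i\delta}\Big)^{ab}\le C\delta^{-ab},$$

so Corollary 1 applies. This covers the oversmoothed priors of [1] with Student or Cauchy coefficients. The prior mass bounds proved there, and used for tempered posteriors in density estimation and classification, consequently give the same adaptive rates for the ordinary posterior, up to $\sqrt{\log n}$. Such an extension is asked for in [10].
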